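\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[1]{label=(\roman*),leftmargin=*}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\oH}{\mathrm{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\oO}{\mathrm{O}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
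\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{nconvention}{Convention}
\theoremstyle{remark}
\newtheorem*{nrem}{Remark}

\begin{document}

\title{A rational Madsen--Weiss theorem away from the middle dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the stable rational cohomology of the classifying spaces of the diffeomorphism groups of connected sums of $S^k\times S^l$, for $k<l\le 2k-4$ with $k+l$ even. It is freely generated by Borel classes and tautological classes, subject to two explicit families of linear relations. The proof shows that the non-linear part of the embedding calculus tower is built from tensor powers of the chains of the manifold. It follows that stabilising with $S^k\times S^l$ has the same effect as stabilising in the middle dimension, up to the cohomology of arithmetic groups.
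\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The characteristic classes of smooth bundles with fibre a compact manifold $M$ and trivialised boundary form the cohomology ring of $\BDiff_\partial(M)$. This ring is rarely known for an individual $M$, but it can become computable after taking connected sums with many copies of a product of spheres. Madsen and Weiss \cite{MW} computed it for surfaces, and Galatius and Randal-Williams \cite{GRW14,GRW18} for connected sums of $S^n\times S^n$ with $n\ge3$. Both proofs use parametrised surgery and rely on the spheres having middle dimension. For $S^k\times S^l$ with $k<l<2k-2$, Perlmutter \cite{Per} proved that the homology also stabilises, which leaves the problem of identifying its stable value. We solve this problem rationally when $k+l$ is even and $l\le 2k-4$. We first state the answer, then the comparison theorem behind it, and then explain the method.

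\subsection*{The stable cohomology}
Let $k+l=2n$, and let $U_h$ be the complement of an open disc in $\sharp^h(S^k\times S^l)$. There are two sources of rational cohomology classes on $\BDiff_\partial(U_h)$. The action on $\oH_k(U_h;\Z)$ gives a map to $\mathrm{BGL}_h(\Z)$, along which we can pull back the \emph{Borel classes} $\beta_{4i+1}$ for $i\ge1$. Fibre integration of a characteristic class $c$ of the vertical tangent bundle gives a \emph{tautological class} $\kappa_c$ of degree $|c|-2n$. We take $c$ from the ring
\[R=\Q[\,e,\,p_i\mid k<4i<4n\,]\]
on the Euler and Pontryagin classes. Any polynomial in Pontryagin classes defines an element of $R$, by setting $p_n=e^2$, and $p_i=0$ if $4i\le k$ or $i>n$. Let $I\subset R^{>2n}$ be the subspace spanned by the following elements of degree greater than $2n$:
\begin{enumerate}
\item the Hirzebruch classes $L_i$, and
\item the products $p_ip_j$ with $4i\le l$ and $4j\le l$.
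\end{enumerate}

\begin{bigthm}\label{thm:A}
Let $k<l\le2k-4$ with $k+l=2n$. The Borel classes and the assignment $c\mapsto\kappa_c$ define a morphism of algebras
\[\Lambda[\beta_5,\beta_9,\ldots]\otimes\Sym\big(R^{>2n}/I\big)\lra\oH^*(\BDiff_\partial(U_h);\Q),\]
where $c$ is placed in degree $|c|-2n$. It is an isomorphism in any given range of degrees once $h$ is large enough.
\end{bigthm}

For $S^6\times S^8$, for example, the generators up to degree $10$ are $\beta_5$, $\kappa_{p_2p_3}$, $\kappa_{ep_2}$, $\beta_9$, $\kappa_{p_2p_4}$, $\kappa_{p_3^2}$, and $\kappa_{p_2^3}$.

\begin{nrem}\
\begin{enumerate}
\item By Perlmutter's theorem, the isomorphism holds in a range of degrees that grows linearly with $h$. Our proof does not use his result.
\item Grey \cite{Grey} proved rational stability for the homotopy automorphisms and block diffeomorphisms of these manifolds, and Stoll \cite{Stoll} expressed the stable cohomology of the homotopy automorphisms in terms of a graph complex, extending work of Berglund and Madsen \cite{BM}. Block diffeomorphisms approximate diffeomorphisms only in a range that depends on $k$ and not on $h$.
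\item In odd dimensions, Ebert and Reinhold \cite{ER} computed the stable rational cohomology for $S^k\times S^{k+1}$ in degrees below approximately $k$. There are also surgery-theoretic results on related moduli spaces \cite{BP,HP,LF}. We do not treat odd dimensions, torsion, or the case $l>2k-4$.
\end{enumerate}
\end{nrem}

\subsection*{Changing the stabilising manifold}
Let $W_g$ be the complement of an open disc in $\sharp^g(S^n\times S^n)$, and let $M_{g,h}=W_g\natural U_h$. For $M$ one of these manifolds, let $T(M)$ be a component of the classifying space for $M$-bundles with a trivialisation of the vertical tangent bundle over the $(l+1)$-skeleton (see Section~\ref{sec:moduli}). The action on homology maps $T(M)$ to the classifying space of an arithmetic group. The stable cohomology classes of this group map it further to a product $K(M)$ of rational Eilenberg--MacLane spaces. We write $\check T(M)$ for the homotopy fibre of $T(M)\to K(M)$, and $H$ for the local system of reduced rational chains of $M$.

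\begin{bigthm}\label{thm:B}
Let $k<l\le2k-4$ with $k+l=2n$, and let $s\ge0$. The maps
\[\check T(W_g)\lra\check T(M_{g,h})\longleftarrow\check T(U_h)\]
induce isomorphisms on homology with coefficients in $H^{\otimes s}$, in any given range of degrees once $g$ and $h$ are large enough.
\end{bigthm}

Informally, the stable moduli space decomposes rationally into an arithmetic part and a part which does not depend on the product of spheres used to stabilise. The second part is known from the case of $W_g$.

\subsection*{Polynomiality of the layers}
The method resembles an argument of Krannich and Kupers \cite[Section 3]{KK}. To prove that a double stabilisation map is null, they do not compute the automorphisms of the rational $E_d$-operad. They filter them by arity, and describe each layer by the cohomology of a configuration space relative to its boundary, with coefficients in the homotopy groups of configuration spaces. They then record only how the Grothendieck--Teichm\"uller group acts on these pieces. The action alone forces a space of homotopy fixed points to be trivial, whatever the differentials are. This leads to their decomposition of a moduli space into tangential data and an independent remainder.

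We study the embedding calculus tower of $M$, with the group of derived isometries of $H$ as the symmetry group. The role of their cyclotomic modules is played by shifted tensor powers of $H$. We show that the part of the tower which is not seen by $H$ and its intersection form is built from such tensor powers, naturally in $M$ (Theorem~\ref{thm:polynomial}). Their stable coinvariants are the same for $W_g$, $U_h$, and $M_{g,h}$, and Theorem~\ref{thm:B} follows without computing a differential. To deduce Theorem~\ref{thm:A}, we restore the low Pontryagin classes as independent coordinates.

Several ingredients are borrowed. Kupers and Randal-Williams \cite{KRWalg} analysed the homotopy groups of the same layers for $W_g$ as representations of an arithmetic group. Our Section~\ref{sec:layers} refines their analysis to the level of chain complexes, which is what lets us compare different manifolds. The passage from diffeomorphisms to self-embeddings is due to Weiss \cite{Wei21} and Kupers \cite{Kup}. The invariant theory in Section~\ref{sec:linear} is of the kind used in \cite{BM,KRW,Stoll}.

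\section{Preliminaries}

\begin{nconvention}
We work with $\infty$-categories, and (co)chains are rational. Complexes are graded homologically, $E[m]$ is the shift up by $m$, and $E^\vee$ is the dual. A complex is \emph{$m$-connective} if its homology vanishes below degree $m$. A \emph{local system} on a space is a functor to the derived category of $\Q$. A statement holds \emph{stably} if it holds in each fixed degree once $g$ and $h$ are large enough. Throughout, $d=2n=k+l$ and $k<l\le2k-4$. In particular $k\ge6$.
\end{nconvention}

\subsection{Tangent complexes}
For a pointed connected nilpotent space $X$ of finite rational type, let $\TT X$ be the dual of the derived indecomposables of its augmented algebra of polynomial forms. This is functorial in $X$. We use the following standard facts from rational homotopy theory \cite{Qui,Sul}.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} We have $\oH_*(\TT X)=\pi_*(X)\otimes\Q$. Suppose $X$ is the base point component of a finite limit of simply connected spaces, or of a space of sections of a bundle of such over a finite CW pair. Then the map from $\TT X$ to the corresponding limit of tangent complexes is an isomorphism on homology in positive degrees.
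\item\label{T2} If $X$ is simply connected, then $\TT X$ is the limit of a natural tower whose $b$th layer is $(\mathrm{Lie}(b)\otimes_{\Sigma_b}(\widetilde C_*(X)[-1])^{\otimes b})[1]$ for $b\ge1$. The map to the first stage is the Hurewicz map.
\item\label{T3} If $X$ is simply connected, then $\widetilde C_*(X)$ has a natural exhaustive filtration with quotients $\Sym^b(\TT X)$ for $b\ge1$.
\end{enumerate}

\subsection{The moduli spaces}\label{sec:moduli}
Let $M$ be one of $W_g$, $U_h$, $M_{g,h}$. Write its boundary as a union of two discs $\partial_0M$ and $\partial_1M$. Then $M$ is obtained from a collar on $\partial_0M$ by attaching handles whose indices lie in $\{k,n,l\}$. By an \emph{inclusion} $M_0\subset M_1$ we mean $W_g\subset M_{g,h}$, $U_h\subset M_{g,h}$, or the identity of $U_h$. In the first two cases we write $M_1=M_0\cup N$, with $N$ glued along $\partial_0M_0$ and $\partial_0M_1\subset N$.

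The complex $H=\widetilde C_*(M)$ is $k$-connective. Poincar\'e duality gives an equivalence
\begin{equation}\label{eq:PD}
H[-d]\simeq C^*(M,\partial_0M),
\end{equation}
under which the map induced by an inclusion corresponds to extension by zero.

Let $\theta\colon B\to\mathrm{BO}(d)$ be the $(l+1)$-connected cover. Its fibre is $\tau_{\le l}\oO$, and
\[\oH^*(B;\Q)=\Q[\,e,\,p_i\mid l+1<4i<4n\,].\]
Fix $\theta$-structures $\ell$ on our manifolds, compatible with inclusions. As $\Omega^{d-1}\tau_{\le l}\oO$ is contractible, it makes no difference whether $\theta$-structures are fixed on $\partial M$ or only on $\partial_0M$. We define $T(M)$ as the component of $\ell$ in the homotopy orbits of $\Diff_\partial(M)$ acting on the space of $\theta$-structures fixed on the boundary.

Let $G_g$ be the isometry group of the intersection form of $W_g$, which is $\mathrm{Sp}_{2g}$ or $\oO_{g,g}$. The action on $\oH_n$ and $\oH_k$ defines a homomorphism
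\begin{equation}\label{eq:action}
\pi_0\Diff_\partial(M_{g,h})\lra G_g(\Z)\times\GL_h(\Z).
\end{equation}
We write $J$ for its kernel and $\Gamma$ for the image of $\pi_1T(M_{g,h})$.

\begin{lem}\label{lem:twists}
The group $J$ contains elements that act on homotopy classes of $\theta$-structures by translations, and these generate a subgroup of finite index in the group of all translations. The group $\Gamma$ has finite index in $G_g(\Z)\times\GL_h(\Z)$.
\end{lem}

\begin{proof}
As $M$ is homotopy equivalent to a wedge of spheres, the homotopy classes of $\theta$-structures form a torsor for $\bigoplus_{a>0}\oH^a(M;\pi_a\oO)$. Take a summand $S^a\times S^b$, with the factors in either order, and a map $f\colon S^a\to\SO(b)$ which is trivial near the base point. The diffeomorphism $(x,y)\mapsto(x,f(x)y)$ extends by the identity to an element of $J$. It translates $\theta$-structures on the sphere $S^a$ by the stabilisation of $f$ and does not change them on the other spheres. Since $a\le2b-4$, the map $\pi_a\SO(b)\to\pi_a\oO$ is rationally surjective. This proves the first claim.

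It follows that $\Gamma$ has finite index in the image of \eqref{eq:action}. This image contains a subgroup of finite index of $G_g(\Z)$ by \cite{Kre}. It contains the elementary matrices in $\GL_h(\Z)$, because these are realised by handle slides of $\natural^h(S^k\times D^{l+1})$.
\end{proof}

\subsection{Tautological classes}\label{sec:kappa}
Let $\pi\colon\overline E\to\BDiff_\partial(M)$ be the universal bundle with its fibres capped off by a disc, and use the centre of the disc as a section. The reduced fibrewise cochains of $\pi$ split as $H[-d]\oplus\Q[-d]$, where the first summand is the fibre of the integration map. Its inclusion is a class $\epsilon\in\oH^d(\overline E;H^\vee)$. For a characteristic class $c$ of oriented vector bundles, we set
\[\kappa_{c,s}=\pi_!(c\cdot\epsilon^s)\in\oH^{|c|+(s-1)d}\big(\BDiff_\partial(M);(H^\vee)^{\otimes s}\big).\]
These classes are $\Sigma_s$-invariant, $\kappa_{c,0}=\kappa_c$, and $\kappa_{1,2}$ is the intersection form $\omega$. They are compatible with inclusions if $s\ge1$ or $|c|>d$.

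For a space $X$ over $T(M)$, the groups $\oH^*(X;(H^\vee)^{\otimes s})$ for $s\ge0$ form a commutative algebra $\cH(X)$ in symmetric sequences. Let $\cF$ be the free such algebra on $\Sigma_s$-invariant symbols $\kappa_{c,s}$. Here $c$ runs through the monomials of $\oH^*(B;\Q)$ and $s\ge0$, and we omit $\kappa_{1,1}$ and the $\kappa_{c,0}$ with $|c|\le d$.

\begin{thm}[Galatius--Randal-Williams, Kupers--Randal-Williams]\label{thm:GRW}
The map $\cF\to\cH(T(W_g))$ is stably an isomorphism in each arity $s$.
\end{thm}

This is \cite[Theorem 3.15]{KRW} for the $n$-connected space $B$. It is obtained by applying \cite{GRW14,GRW18} to the tangential structures $B\times K(\Q^r,n+1)$ and decomposing the result under $\GL_r(\Q)$.

\subsection{Arithmetic groups}\label{sec:arith}
We use the following form of Borel's theorems \cite{Bor74,Bor81}.

\begin{thm}[Borel]\label{thm:Borel}
Let $\Gamma\le G_g(\Z)\times\GL_h(\Z)$ have finite index. Stably, $\oH^*(\Gamma;\Q)$ is the free graded-commutative algebra on classes $\sigma_{4i-d}$ for $4i>d$, pulled back from $G_g(\Z)$, and classes $\beta_{4i+1}$ for $i\ge1$, pulled back from $\GL_h(\Z)$. If $E$ is a summand of a fixed tensor product of the standard representations and their duals, then
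\[\oH^*(\Gamma;\Q)\otimes E^{G_g\times\GL_h}\lra\oH^*(\Gamma;E)\]
is stably an isomorphism. The same holds for each of the two factors separately.
\end{thm}

By the family signature theorem \cite{Ati,RW}, we can choose $\sigma_{4i-d}$ so that it pulls back to $\kappa_{L_i}$. The same theorem shows that $\kappa_{L_i}=0$ for $U_h$, which has no middle homology.

Set $K(W_g)=\prod_{4i>d}K(\Q,4i-d)$ and $K(U_h)=\prod_{i\ge1}K(\Q,4i+1)$, and let $K(M_{g,h})$ be their product. Pointed maps representing the classes $\sigma$ and $\beta$ give maps $\mathrm{B}\Gamma\to K(M)$ that are compatible with inclusions. For any space $X$ over $\mathrm{B}\Gamma$, we write $\check X$ for the homotopy fibre of $X\to K(M)$.

\section{Polynomiality of the layers}\label{sec:layers}

\subsection{Strategy of proof}
Let $\Aut(H,\omega)$ be the space of derived automorphisms of $H$ together with its intersection form $\omega\colon\Sym^2H\to\Q[d]$. Its group of components is $G_g(\Q)\times\GL_h(\Q)$. The \emph{linear moduli space} $\cB(M)$ is the covering space of $\mathrm{B}\Aut(H,\omega)$ with fundamental group $\Gamma$. There is a map
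\[T(M)\lra\cB(M)\]
with connected fibre $F$. It is compatible with inclusions, which act on the target by adding an orthogonal summand. We will describe the chains of $F$ just well enough to lift homology equivalences from $\cB$ to $T$.

A \emph{local system on a map} $f\colon X_0\to X_1$ consists of local systems $E_i$ on $X_i$ and a morphism $E_0\to f^*E_1$. We write $C_*(X_\bullet;E)$ for the cofibre of $C_*(X_0;E_0)\to C_*(X_1;E_1)$. For an inclusion $M_0\subset M_1$, the complexes $H$ form a local system on $\cB(M_\bullet)$, and hence on $T(M_\bullet)$. So does
\[\cN=\mathrm{fib}\big(C_*(F)\to\Q\big).\]

\begin{dfn}
A local system is \emph{built from} a collection of local systems if it lies in the smallest class which contains the collection and has the following two properties.
\begin{enumerate}
\item It is closed under finite sums, retracts, and extensions.
\item It contains each local system which, for every $m$, is related to a member of the class by a zig-zag of $m$-connected maps.
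\end{enumerate}
A \emph{cell of connectivity $c$} is a local system $H^{\otimes s}[c-ks]$ with $c\ge1$ and $0\le s\le3c$. A local system is \emph{polynomial} if it is built from cells.
\end{dfn}

A cell of connectivity $c$ is $c$-connective, and there are finitely many cells of each connectivity. Polynomial local systems are therefore $1$-connective. They are closed under tensor products, symmetric powers, and positive shifts.

\begin{thm}\label{thm:polynomial}\
\begin{enumerate}
\item\label{poly:i} The kernel of $\pi_1T(M)\to\Gamma$ is finite.
\item\label{poly:ii} For any inclusion, the pullback of $\cN$ to $T(M_\bullet)$ is polynomial.
\end{enumerate}
\end{thm}

The proof takes up the rest of this section. We first record the consequence that we need, which is a comparison argument in the style of Zeeman.

\begin{prop}\label{prop:ascent}
Fix an inclusion, and let $E$ be a local system on $\check\cB(M_\bullet)$ which is $m_0$-connective for some $m_0$ independent of $g$ and $h$. If $C_*(\check\cB(M_\bullet);E\otimes H^{\otimes s})$ is stably acyclic for every $s\ge0$, then so is $C_*(\check T(M_\bullet);E\otimes H^{\otimes s})$.
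\end{prop}

\begin{proof}[Proof assuming Theorem~\ref{thm:polynomial}]
Write $C_\cB(-)$ and $C_T(-)$ for the two functors. We prove the following by induction on $m$: for each $s$, the complex $C_T(E\otimes H^{\otimes s})$ is $(m+ks)$-connective for large $g$ and $h$. This is clear for $m=m_0$.

Assume it for $m$, fix $s$, and set $E'=E\otimes H^{\otimes s}$ and $t=m+ks+1$. If $P$ is a cell of connectivity $c$, then $C_T(E'\otimes P)$ is $t$-connective for large $g$ and $h$, by the inductive hypothesis. For $c>m-m_0$ this holds for all $g$ and $h$, and only finitely many other cells remain. So for large $g$ and $h$, the complex $C_T(E'\otimes P)$ is $t$-connective for \emph{all} polynomial $P$, in particular for $P=\cN^{\otimes j}$ with $j\ge1$.

The map $\check T\to\check\cB$ is a pullback of $T\to\cB$, so there are cofibre sequences
\[C_\cB(E'\otimes\cN^{\otimes j+1})\lra C_T(E'\otimes\cN^{\otimes j})\lra C_\cB(E'\otimes\cN^{\otimes j})\qquad(j\ge0).\]
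As $\cN$ is $1$-connective, $C_\cB(E'\otimes\cN^{\otimes j})$ is $t$-connective for large $j$. By downward induction this holds for all $j\ge1$. The sequence for $j=0$ and the hypothesis now show that $C_T(E')$ is $t$-connective for large $g$ and $h$.
\end{proof}

\subsection{Linearised embeddings}
Consider the open subsets $O\subset M\setminus\partial_1M$ that contain a collar of the interior of $\partial_0M$. Call $O$ \emph{special} if it is the disjoint union of such a collar and finitely many open discs. Let $\Emb(O)$ be the space of embeddings $O\hookrightarrow M$ which are the inclusion near $\partial_0M$, together with a homotopy, fixed there, from the pullback of $\ell$ to $\ell|_O$. It is pointed by the inclusion. We write $\Emb(M)$ for its value on $M\setminus\partial_1M$, and similarly for other functors. We use two results.

\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} There is a fibre sequence $\Diff_\partial(D^d)\to\Omega T(M)\to\Emb(M)$ over the component of the inclusion. The disc is a collar of $\partial_1M$, so the sequence is compatible with inclusions and with conjugation, which acts trivially on the first term. The groups $\pi_*\Diff_\partial(D^d)$ are finitely generated \cite{Kup}, and $\pi_0\Diff_\partial(D^d)$ is finite.

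\item\label{E2} Let $\Phi$ be an isotopy invariant contravariant functor on special sets, with values in pointed spaces or complexes, which is trivial on the collar. Extend it to all $O$ by taking the limit over special subsets. Then $\Phi(M)$ is the limit of a tower \cite{Wei99} with the following layers. Let $\Phi_r$ be the bundle over $\Conf_r(M)$ whose fibre at $x$ is the total fibre of the cube that sends $S\subseteq\{1,\ldots,r\}$ to the value of $\Phi$ on the collar together with small discs around the points $x_i$ for $i\in S$. The $r$th layer consists of the $\Sigma_r$-equivariant sections of $\Phi_r$ that are trivial near the subspace $\Delta_r\subset M^r$ where two points agree or one lies in $\partial_0M$. For $\Phi=\Emb$ the extension agrees with the original functor on $M$, because all handles have index at most $d-3$ \cite{GW,GK}.
\end{enumerate}
These constructions can be carried out in families \cite{BW}, and we do so over $T(M)$.

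The Thom class of the diagonal gives a form $\omega_O\colon\Sym^2\widetilde C_*(O)\to\Q[d]$ which is natural for orientation-preserving embeddings. We define the space of \emph{linearised embeddings} $\Lin(O)$ as the fibre over $\omega_O$ of
\[\Map(\widetilde C_*(O),H)\lra\Map(\Sym^2\widetilde C_*(O),\Q[d]),\qquad f\mapsto f^*\omega.\]
Taking chains gives a natural map $\Emb(O)\to\Lin(O)$. Both $\widetilde C_*(O)$ and its tensor square are the colimits of their values on special subsets, so $\Lin$ agrees with the extension of its restriction to special sets. The invertible components of $\Lin(M)$ form $\Aut(H,\omega)$. If $O$ is special with $r$ discs, there is a fibre sequence
\begin{equation}\label{eq:lin}
\textstyle\prod_{1\le i\le j\le r}K(\Q,d-1)\lra\Lin(O)\lra(\Omega^\infty H)^r.
\end{equation}
For special $O$, both $\Emb(O)$ and $\Lin(O)$ are simply connected, and we set
\[\ff(O)=\mathrm{fib}\big(\TT\Emb(O)\to\TT\Lin(O)\big).\]
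We extend $\ff$ as in \ref{E2}.

We need the tower of $\ff$ to be natural for an inclusion $M_1=M_0\cup N$. Write $\ff^{(0)}$ and $\ff^{(1)}$ for the two functors. Extension by the identity of $N$ gives a natural map $\ff^{(0)}(O)\to\ff^{(1)}(O\cup N)$. The $r$th stage of the target is polynomial of degree at most $r$ in $O$, in the sense of \cite{Wei99}, so we obtain a map of towers. A map from a homogeneous functor of degree $r$ to a polynomial functor of degree at most $r$ is determined by its effect on total fibres of $r$ discs. Hence the map on $r$th layers applies the natural map $\ff^{(0)}_r\to\ff^{(1)}_r$ and extends sections by zero.

\subsection{The layers}
In the next lemma we view $\ff_r$ as a local system on the map between the fibrewise configuration spaces over $T(M_0)$ and $T(M_1)$.

\begin{lem}\label{lem:coefficients}
The local system $\ff_r$ is built from pullbacks of local systems $H^{\otimes b}[m]$ with
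\[kb+m\ \ge\ rl+\max(1,\,r+b-2).\]
\end{lem}

\begin{proof}
We will meet the local systems $H^{\otimes b}[a(d-2)-b+1]$ with $a\ge r-1$. For these, $kb+m-rl$ is at least
\begin{equation}\label{eq:estimate}
(r-1)(d-2)+b(k-1)+1-rl\ \ge\ (r+b-3)(k-2)+(2k-l-3).
\end{equation}
Since $l\le2k-4$, this is at least $r+b-2$ whenever $r+b\ge3$.

Let $r=1$. The space of embeddings of one disc fibres over $M$ with fibre $\Omega B$. Both terms in the definition of $\ff_1$ map to $H$, the first by the Hurewicz map of $M$. By \ref{T2} and \eqref{eq:lin}, the system $\ff_1$ is thus built from $\TT\Omega B$, from $\Q[d-2]$, and from the systems above with $a=0$ and $b\ge2$. The system $\TT\Omega B$ is pulled back from the simply connected space $B$. Its Postnikov filtration therefore shows that it is built from constant systems $\Q[m]$ with $m\ge l+1$. All these pieces satisfy the inequality.

Let $r\ge2$. The factors $\Omega B$ do not contribute to the total fibre of $\Emb$. By forgetting the last point, this total fibre is identified with that of the cube $S\mapsto M\setminus x_S$ for $S\subseteq\{1,\ldots,r-1\}$, based at $x_r$. There is a cofibre sequence
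\[\Q[d-1]^{\oplus S}\lra\widetilde C_*(M\setminus x_S)\lra H,\]
natural in $S$ and in the inclusion, whose first term is constant because $M$ is oriented. Apply \ref{T2} and filter each layer by this sequence. The quotients consist of Lie words in $H[-1]$ and in one letter of degree $d-2$ for each element of $S$. Taking total fibres retains the words in which each of the $r-1$ letters occurs. So the tangent complex of the total fibre of $\Emb$ is built from the systems above, where $a\ge r-1$ counts the letters and $b$ the copies of $H$.

For $r\ge3$, the total fibre of $\Lin$ is trivial by \eqref{eq:lin}, and we are done by \eqref{eq:estimate}. For $r=2$, it is $K(\Q,d-1)$. The sphere linking $x_1$ maps to a generator of its homotopy, since it is dual to the Thom class. So the map of total fibres is the truncation to the bottom homology group, and $\ff_2$ is built from the words other than $(a,b)=(1,0)$. Those with $b\ge1$ are covered by \eqref{eq:estimate}. For $b=0$ and $a\ge2$ we have $m-2l\ge2k-3\ge1$.
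\end{proof}

\begin{lem}\label{lem:f}
The local system $\ff(M)$ on $T(M_\bullet)$ is polynomial.
\end{lem}

\begin{proof}
The complex $C^*(M^r,\Delta_r)$ is the total fibre of a diagram indexed by the lattice of partitions of $\{1,\ldots,r\}$. Its value at a partition with $j$ blocks is $C^*(M,\partial_0M)^{\otimes j}$. A chain of partitions from the discrete one to one with $j$ blocks has length at most $r-j$. By \eqref{eq:PD}, the complex is therefore built from
\[H^{\otimes j}[-dj-i]\qquad\text{with }1\le j\le r\text{ and }0\le i\le r-j.\]
This is natural for extension by zero, which is induced by the collapse map $M_1/\partial_0M_1\to M_0/\partial_0M_0$. Each piece is $(-rl)$-connective.

The sections of a local system pulled back from $T(M)$ are obtained by tensoring it with $C^*(M^r,\Delta_r)$, and taking $\Sigma_r$-invariants is a retract. By Lemma~\ref{lem:coefficients}, the $r$th layer is thus built from systems $H^{\otimes s}[c-ks]$ with $s\le r+b$ and $c\ge\max(1,r+b-2)$. These satisfy $s\le c+2\le3c$, so they are cells. The $r$th layer is $(r-2)$-connective, so the limit of the tower is polynomial.
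\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polynomial}]
For \ref{poly:i}, let $\Emb_\Q$ be the extension of the functor $O\mapsto\Emb(O)_\Q$ on special sets. The layers of the tower of $\Emb$ are spaces of sections over finite complexes with simply connected fibres of finite type, and their connectivity tends to infinity. Rationalising such fibres is finite-to-one on components, by the obstruction theory of \cite[Chapter II]{HMR} applied along a principal refinement of the tower. So $\pi_0\Emb(M)\to\pi_0\Emb_\Q(M)$ is finite-to-one.

The fibre of $\Emb_\Q(M)\to\Lin(M)$ over the identity is connected. Indeed, its $r$th layer is a space of sections over a pair with no cohomology above degree $rl$, and the fibre is $rl$-connected by Lemma~\ref{lem:coefficients}. Hence only finitely many components of $\Emb(M)$ induce the identity on homology. Now \ref{poly:i} follows from \ref{E1}.

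For \ref{poly:ii}, note that after pullback to $T(M)$ the fibre $F$ is fibrewise pointed. Its fibrewise loop space is the fibre of $\Omega T(M)\to\Aut(H,\omega)$ with the conjugation action. By \ref{T1} and \ref{E2}, the values on $M$ of the extensions of $\TT\Emb$ and $\TT\Lin$ agree in positive degrees with the tangent complexes of the identity components of $\Emb(M)$ and $\Lin(M)$. Since $\ff(M)$ is $1$-connective, it is the fibre of the map between these tangent complexes, and $\pi_1\Emb(M)\to\pi_1\Lin(M)$ is rationally surjective. With \ref{E1} and \ref{poly:i}, we conclude that $\pi_1F$ is an extension of a finite group by an abelian torsion group. We also obtain a cofibre sequence of local systems
\[\TT\big(\Diff_\partial(D^d)_0\big)[1]\lra\TT\widetilde F\lra\ff(M)[1],\]
where $\widetilde F$ is the universal cover and the first term is constant. So $\TT\widetilde F$ is polynomial, and by \ref{T3} so is $\widetilde C_*(\widetilde F)$.

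Finally, $\pi_1F$ acts on $\oH_*(\widetilde F)$ through the kernel of $\pi_1T(M)\to\Gamma$. This kernel acts trivially on the homology of cells, so it acts unipotently on $\oH_*(\widetilde F)$. Being finite, it acts trivially. As $\pi_1F$ is locally finite, $\widetilde C_*(\widetilde F)\to\widetilde C_*(F)=\cN$ is an equivalence.
\end{proof}

The same description of the layers gives the following, as in \cite{KRWalg}.

\begin{lem}\label{lem:unipotent}
For $i\ge2$, the group $\pi_i(\BDiff_\partial(M))\otimes\Q$ is finite-dimensional and $J$ acts on it unipotently.
\end{lem}

\begin{proof}
Repeat the proofs of Lemmas~\ref{lem:coefficients} and \ref{lem:f} for $\TT\Emb$, without $\theta$-structures. The factor $\Omega B$ is replaced by $\SO(d)$. Its tangent complex is again built from constant systems, and it only affects the first layer. Each layer is built from shifts of tensor powers of $H$, and the connectivity of the pieces tends to infinity. The group $J$ acts trivially on the homology of each piece. Conclude with \ref{E1}.
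\end{proof}

\section{The linear moduli spaces}\label{sec:linear}

For $M=U_h$ we write $A=\tau_{\ge l}H$, which is a local system on $\cB(U_h)$ with a map to $H$.

\begin{prop}\label{prop:linear}The following hold stably.
\begin{enumerate}
\item\label{lin:i} For each of $W_g$, $U_h$, $M_{g,h}$, the group $\oH^*(\check\cB(M);(H^\vee)^{\otimes s})$ has a basis indexed by the perfect matchings of the $s$ factors, given by the corresponding products of $\omega$.
\item\label{lin:ii} For $M=U_h$, the map
\[\oH^*\big(\check\cB(M);(H^\vee)^{\otimes s+t}\big)\lra\oH^*\big(\check\cB(M);(H^\vee)^{\otimes s}\otimes(A^\vee)^{\otimes t}\big)\]
is surjective. Its kernel is spanned by the matchings which pair two of the last $t$ factors.
\end{enumerate}
\end{prop}

\begin{proof}
Identify $H$ with the graded vector space $H_k\oplus H_n\oplus H_l$. As $\omega$ is nondegenerate, $\Aut(H,\omega)$ is modelled by the simplicial group of isometries of $H$ over polynomial forms on simplices. This is the semidirect product of $G_g(\Q)\times\GL_h(\Q)$ with the exponential group of the nilpotent graded Lie algebra $\fn$ of skew endomorphisms of positive degree. Using $\omega$, we have
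\[\fn\cong\big((H_n\otimes H_l)\oplus\Lambda^2H_l\big)[-d],\]
where the exterior square is graded and the bracket contracts the two copies of $H_n$. For $E$ one of our coefficient systems, the cochains of $\cB(M)$ are thus $C^*(\Gamma;C^*(\fn;E))$. By Theorem~\ref{thm:Borel} their cohomology is stably
\[\oH^*(K(M))\otimes\oH^*(\fn;E)^{G_g\times\GL_h}.\]
The Eilenberg--Moore spectral sequence shows that the cohomology of $\check\cB(M)$ is the second factor.

By the fundamental theorems of invariant theory, the invariants in $C^*(\fn;E)$ stably have a basis of complete contractions of indices. An index $H_n^\vee$ is contracted with another $H_n^\vee$, and an index $H_l^\vee$ with an $H_k^\vee$. Every factor $\fn^\vee$ has two indices, at least one of which is $H_l^\vee$, and none of which is $H_k^\vee$. A contraction is therefore a union of paths, each joining two tensor factors of $E$ and passing through at most two factors $\fn^\vee$. The differential inserts a factor $\fn^\vee$ into a path. So the complex of invariants is a direct sum, over the perfect matchings of the factors of $E$, of tensor products of the complexes for two factors.

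It remains to treat two factors. We grade by the number of factors $\fn^\vee$, and begin with $E=H^\vee\otimes H^\vee$. In each case the cocycles of grade $0$ are the $\fn$-invariant forms, which are the multiples of $\omega$.
\begin{itemize}[leftmargin=*]
\item For $W_g$, the complex has dimension $1$ in grade $0$ and is zero otherwise.
\item For $U_h$, grade $0$ is spanned by the contractions of $H_k^\vee\otimes H_l^\vee$ and $H_l^\vee\otimes H_k^\vee$. Grade $1$ is spanned by the path through $(\Lambda^2H_l)^\vee$. The differential has rank $1$.
\item For $M_{g,h}$, grade $0$ has in addition the contraction of $H_n^\vee\otimes H_n^\vee$. Grade $1$ has in addition two paths through one factor $(H_n\otimes H_l)^\vee$, and grade $2$ is spanned by the path through two such factors. The dimensions are $3,3,1$, and the first differential has rank $2$. The second differential is nonzero on the path through $(\Lambda^2H_l)^\vee$: the bracket of $\fn$ contributes the path of grade $2$, and $\fn$ acts trivially on $H_k^\vee$.
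\end{itemize}
In all three cases the cohomology is spanned by $\omega$, which proves \ref{lin:i}. For $U_h$ and $E=H^\vee\otimes A^\vee$, the only invariant is the restriction of $\omega$. For $E=A^\vee\otimes A^\vee$ there is none. This proves \ref{lin:ii}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The form $\omega$ is compatible with inclusions. So by Proposition~\ref{prop:linear} \ref{lin:i}, the complex $C_*(\check\cB(M_\bullet);H^{\otimes s})$ is stably acyclic for both inclusions into $M_{g,h}$. Apply Proposition~\ref{prop:ascent} with $E=\Q$.
\end{proof}

\section{The stable cohomology}

From now on we abbreviate $T=T(U_h)$ and $\cB=\cB(U_h)$.

\subsection{Twisted cohomology with $\theta$-structures}
Let $\overline\cF$ be the quotient of $\cF$ by the ideal generated by the $\kappa_{L_i,0}$ for $4i>d$, where $L_i$ is restricted to $B$.

\begin{prop}\label{prop:theta}
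The restrictions of the $L_i$ to $B$ are nonzero for $4i>d$. The maps
\[\overline\cF\lra\cH(\check T)\qquad\text{and}\qquad\Lambda[\beta_5,\beta_9,\ldots]\otimes\overline\cF\lra\cH(T)\]
are stably isomorphisms in each arity.
\end{prop}

\begin{proof}
Every monomial in the Pontryagin classes of degree $4i$ has a nonzero coefficient in $L_i$ \cite{BB}. Every integer $i>n/2$ is a sum of integers $j$ with $n/2\le j\le n$, and the corresponding $p_j$ are algebraically independent in $\oH^*(B;\Q)$ because $2n>l+1$. This proves the first claim.

By Theorem~\ref{thm:GRW} and the family signature theorem, $\cH(T(W_g))$ is therefore stably a free module over $\oH^*(K(W_g))$ with quotient $\overline\cF$. The Eilenberg--Moore spectral sequence gives $\overline\cF\cong\cH(\check T(W_g))$. As the $\kappa_{c,s}$ are compatible with inclusions, Theorem~\ref{thm:B} gives $\overline\cF\cong\cH(\check T)$. All these classes extend to $T$, so the last claim follows from the Leray--Hirsch theorem for $\check T\to T\to K(U_h)$.
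\end{proof}

\subsection{Truncated coefficients}
The Pontryagin classes that $\theta$ trivialises will take values in the local system $V$ defined by
\[\overline V=\bigoplus_{k<4i\le l+1}H[4i-d]\qquad\text{and}\qquad V=\tau_{\ge1}\overline V.\]
The $i$th summand of $V$ is $A[4i-d]$ if $4i\le l$, and all of $H[4i-d]$ if $4i=l+1$. Each monomial of $R$ has the form $c\,p_{i_1}\cdots p_{i_s}$, with $c$ a monomial of $\oH^*(B;\Q)$ and $k<4i_t\le l+1$. Placing the $t$th tensor factor of $\kappa_{c,s}$ in the summand $i_t$ defines a class
\[[c\,p_{i_1}\cdots p_{i_s}]\in\oH^*(T;\Sym^s\overline V{}^\vee)\]
whose degree is that of the monomial minus $d$. We use the same symbol for its restriction to $V$.

\begin{prop}\label{prop:truncated}
Stably, $\bigoplus_s\oH^*(T;\Sym^sV^\vee)$ is generated as an algebra by the Borel classes and the classes $[u]$ for monomials $u\in R^{>d}$. In each total degree it has the same dimension as the source of the map in Theorem~\ref{thm:A}.
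\end{prop}

\begin{proof}
Let $Q$ be the graded vector space with a basis element for each monomial $p_ip_j$ with $k<4i,4j\le l$, placed in the degree of $[p_ip_j]$. The form $\omega$ defines a map of local systems $Q\to\Sym^2\overline V{}^\vee$ on $\cB$. Its composition with the map to $\Sym^2V^\vee$ is null, because $A^\vee\otimes A^\vee$ lies in cohomological degree $2l>d$. We obtain a map
\begin{equation}\label{eq:koszul}
\Sym(\overline V{}^\vee)\otimes^{\mathbf L}_{\Sym(Q)}\Q\lra\Sym(V^\vee)
\end{equation}
of algebras of local systems. It preserves the grading by polynomial degree if $Q$ is placed in degree $2$.

By Proposition~\ref{prop:linear} \ref{lin:i}, the cohomology of $\check\cB$ with coefficients in $\Sym(\overline V{}^\vee)\otimes(H^\vee)^{\otimes s}$ is stably free over $\Sym(Q)$, in each polynomial degree. By part \ref{lin:ii}, its quotient by $Q$ is the cohomology with $\overline V$ replaced by $V$. So \eqref{eq:koszul} stably induces an isomorphism on the cohomology of $\check\cB$ after tensoring with any $(H^\vee)^{\otimes s}$. Apply Proposition~\ref{prop:ascent} to the identity inclusion, with $E$ the dual of a homogeneous part of \eqref{eq:koszul}. It shows that \eqref{eq:koszul} stably induces an isomorphism on the cohomology of $\check T$.

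By Proposition~\ref{prop:theta}, the algebra $\oH^*(\check T;\Sym\overline V{}^\vee)$ is stably free on the classes $[c\,p_{i_1}\cdots p_{i_s}]$ with $(c,s)\ne(1,1)$ and with $|c|>d$ if $s=0$, modulo the $\kappa_{L_i,0}$. The basis of $Q$ maps to some of the free generators. Hence $\oH^*(\check T;\Sym V^\vee)$ is obtained by omitting these generators.

The monomials that remain all have degree greater than $d$. Indeed, a nonconstant $c$ has degree at least $l+2$, each $p_{i_t}$ has degree at least $k+1$, and $3(k+1)>d$; a remaining product $p_ip_j$ has a factor of degree $l+1$. Conversely, each monomial of degree greater than $d$ occurs, except for those in $Q$. The $L_i$ are linearly independent of the monomials in $Q$, because they have nonzero restriction to $B$. So the generators have the graded dimension of $R^{>d}/I$. We pass from $\check T$ to $T$ by the Leray--Hirsch theorem.

In a given total degree only finitely many $s$ contribute, since $V$ is $1$-connective. So a single bound on $h$ suffices.
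\end{proof}

\subsection{Restoring the low Pontryagin classes}
Let $X\to\BDiff_\partial(U_h)$ be the finite cover corresponding to the preimage of $\Gamma$. The map $T\to\cB$ factors through $X$.

For $4i\le l+1$, the class $p_i\in\oH^{4i}(\overline E)$ vanishes on the section and has negative degree after fibre integration. By the splitting in Section~\ref{sec:kappa}, it is the image of a section $x_i$ of $H[4i-d]$. As $p_i$ vanishes on each fibre, $x_i$ lifts uniquely to $\tau_{\ge1}(H[4i-d])$. In particular $p_i=0$ for $4i\le k$, and the remaining $x_i$ form a section $x$ of $V$. By construction,
\begin{equation}\label{eq:kappa}
\kappa_{c\,p_{i_1}\cdots p_{i_s}}=\kappa_{c,s}(x_{i_1},\ldots,x_{i_s}).
\end{equation}
All of this already holds on $\BDiff_\partial(U_h)$. If $4i,4j\le l$, then $x_i$ and $x_j$ take values in shifts of $A$, on which $\omega$ is null, so $\kappa_{p_ip_j}=0$. We also have $\kappa_{L_i}=0$ by Section~\ref{sec:arith}. Thus the morphism in Theorem~\ref{thm:A} is well defined.

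The sections $x$ and $0$ give two augmentations $\Sym(V^\vee)\to\Q$ of algebras of local systems on $X$. We write $\Q_x$ and $\Q_0$ for the resulting modules, and set
\[\cK=\Q_x\otimes^{\mathbf L}_{\Sym(V^\vee)}\Q_0.\]
This is the Koszul complex of the section $x$. On $T$, the $\theta$-structure gives a nullhomotopy of $x$, and so an augmentation of $\cK$.

\begin{lem}\label{lem:zero-locus}
For $E=\Sym^sV^\vee$, the resulting map $\oH^*(X;\cK\otimes E)\to\oH^*(T;E)$ is an isomorphism.
\end{lem}

\begin{proof}
Let $F_X$ be the fibre of $X\to\cB$. By the Serre spectral sequences over $\cB$, it suffices to show that $\oH^*(F_X;\cK)\to\oH^*(F)$ is an isomorphism. On $F_X$ the system $V$ is constant, so $x$ is a map $F_X\to\Omega^\infty V$. The fibre of $F\to F_X$ is a union of components of the space of $\theta$-structures, and the Pontryagin classes identify the $j$th rational homotopy group of that space with $\oH_{j+1}(V)$.

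On fundamental groups, $x$ factors through a homomorphism $J\to\oH_1(V)$ which records the action on $\theta$-structures modulo torsion. Its image is a lattice $\Pi$ of full rank, by Lemma~\ref{lem:twists}. Its kernel is finite, by Theorem~\ref{thm:polynomial} \ref{poly:i}. Let $Y$ be the cover of $\Omega^\infty V$ with fundamental group $\Pi$, so that $C^*(Y)\simeq\Sym(V^\vee)$.

Comparing long exact sequences, the map from $F$ to the fibre of $F_X\to Y$ is an isomorphism on rational homotopy groups in degrees at least $2$. Both spaces are connected, with locally finite fundamental groups. The rational higher homotopy groups of this fibre have finite filtrations by subquotients of those of $X$, $\cB$, and $Y$. By Lemma~\ref{lem:unipotent}, they are finite-dimensional and $\pi_1F_X$ acts on them unipotently. As in the proof of Theorem~\ref{thm:polynomial}, it follows that $F$ has the rational cohomology of the fibre, and that $\Pi$ acts nilpotently on it. The Eilenberg--Moore theorem for nilpotent actions \cite{Dwy} now gives
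\[C^*(F)\simeq C^*(F_X)\otimes^{\mathbf L}_{C^*(Y)}\Q\simeq C^*(F_X;\cK).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Filter the constant local system
\[\Q\simeq\Q_x\otimes^{\mathbf L}_{\Sym(V^\vee)}\Sym(V^\vee)\]
on $X$ by the ideals $\Sym^{\ge s}(V^\vee)$. This filtration is multiplicative, and its quotients are $\cK\otimes\Sym^sV^\vee$. Its $s$th step lies in cohomological degrees at least $s$, because $V$ is $1$-connective. By Lemma~\ref{lem:zero-locus}, we obtain a convergent multiplicative spectral sequence
\[\mathrm{E}_1^s=\oH^*(T;\Sym^sV^\vee)\ \Longrightarrow\ \oH^*(X;\Q).\]

In this model for $\Q$, the section $x$ is homotopic to the tautological element of $V^\vee\otimes V$, which has filtration $1$. By \eqref{eq:kappa}, the class $\kappa_{c\,p_{i_1}\cdots p_{i_s}}$ therefore has a representative of filtration $s$ whose image on the first page is $[c\,p_{i_1}\cdots p_{i_s}]$. The Borel classes are defined on $X$ as well. By Proposition~\ref{prop:truncated}, the first page is thus stably generated by permanent cycles, and the spectral sequence stably collapses.

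It follows that the composition
\[\Lambda[\beta_5,\beta_9,\ldots]\otimes\Sym(R^{>2n}/I)\lra\oH^*(\BDiff_\partial(U_h);\Q)\lra\oH^*(X;\Q)\]
is stably surjective. Its source and target stably have the same finite dimension in each degree, again by Proposition~\ref{prop:truncated}, so it is stably an isomorphism. The second map is injective by transfer. Hence the first map is stably an isomorphism.
\end{proof}

\begin{thebibliography}{GRW18}

\bibitem[Ati69]{Ati} M.~F. Atiyah, \emph{The signature of fibre-bundles}, Global Analysis (Papers in Honor of K. Kodaira), 1969, 73--84.

\bibitem[BB18]{BB} A.~Berglund and J.~Bergstr\"om, \emph{Hirzebruch $L$-polynomials and multiple zeta values}, Math. Ann. \textbf{372} (2018).

\bibitem[BM20]{BM} A.~Berglund and I.~Madsen, \emph{Rational homotopy theory of automorphisms of manifolds}, Acta Math. \textbf{224} (2020).

\bibitem[BW13]{BW} P.~Boavida de Brito and M.~Weiss, \emph{Manifold calculus and homotopy sheaves}, Homology Homotopy Appl. \textbf{15} (2013).

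\bibitem[Bor74]{Bor74} A.~Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974).

\bibitem[Bor81]{Bor81} A.~Borel, \emph{Stable real cohomology of arithmetic groups. II}, Manifolds and Lie groups, Progr. Math. \textbf{14}, 1981.

\bibitem[BP17]{BP} B.~Botvinnik and N.~Perlmutter, \emph{Stable moduli spaces of high-dimensional handlebodies}, J. Topol. \textbf{10} (2017).

\bibitem[Dwy74]{Dwy} W.~G. Dwyer, \emph{Strong convergence of the Eilenberg--Moore spectral sequence}, Topology \textbf{13} (1974).

\bibitem[ER24]{ER} J.~Ebert and J.~Reinhold, \emph{Some rational homology computations for diffeomorphisms of odd-dimensional manifolds}, J. Topol. \textbf{17} (2024).

\bibitem[GRW14]{GRW14} S.~Galatius and O.~Randal-Williams, \emph{Stable moduli spaces of high-dimensional manifolds}, Acta Math. \textbf{212} (2014).

\bibitem[GRW18]{GRW18} S.~Galatius and O.~Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. \textbf{31} (2018).

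\bibitem[GK15]{GK} T.~G. Goodwillie and J.~R. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. \textbf{8} (2015).

\bibitem[GW99]{GW} T.~G. Goodwillie and M.~Weiss, \emph{Embeddings from the point of view of immersion theory. II}, Geom. Topol. \textbf{3} (1999).

\bibitem[Gre19]{Grey} M.~Grey, \emph{On rational homological stability for block automorphisms of connected sums of products of spheres}, Algebr. Geom. Topol. \textbf{19} (2019).

\bibitem[HP19]{HP} F.~Hebestreit and N.~Perlmutter, \emph{Cobordism categories and moduli spaces of odd dimensional manifolds}, Adv. Math. \textbf{353} (2019).

\bibitem[HMR75]{HMR} P.~Hilton, G.~Mislin, and J.~Roitberg, \emph{Localization of nilpotent groups and spaces}, North-Holland, 1975.

\bibitem[KK25]{KK} M.~Krannich and A.~Kupers, \emph{Pontryagin--Weiss classes and a rational decomposition of spaces of homeomorphisms}, arXiv preprint, 2025.

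\bibitem[Kre79]{Kre} M.~Kreck, \emph{Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds}, Lecture Notes in Math. \textbf{763}, 1979.

\bibitem[Kup19]{Kup} A.~Kupers, \emph{Some finiteness results for groups of automorphisms of manifolds}, Geom. Topol. \textbf{23} (2019).

\bibitem[KRW20a]{KRW} A.~Kupers and O.~Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math. Pi \textbf{8} (2020).

\bibitem[KRW20b]{KRWalg} A.~Kupers and O.~Randal-Williams, \emph{The cohomology of Torelli groups is algebraic}, Forum Math. Sigma \textbf{8} (2020).

\bibitem[LF25]{LF} J.~Lobo Fernandes, \emph{Stable moduli spaces of odd-dimensional manifold triads}, arXiv:2510.17986.

\bibitem[MW07]{MW} I.~Madsen and M.~Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. (2) \textbf{165} (2007).

\bibitem[Per16]{Per} N.~Perlmutter, \emph{Homological stability for the moduli spaces of products of spheres}, Trans. Amer. Math. Soc. \textbf{368} (2016).

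\bibitem[Qui69]{Qui} D.~Quillen, \emph{Rational homotopy theory}, Ann. of Math. (2) \textbf{90} (1969).

\bibitem[RW24]{RW} O.~Randal-Williams, \emph{The family signature theorem}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{154} (2024).

\bibitem[Sto24]{Stoll} R.~Stoll, \emph{The stable cohomology of self-equivalences of connected sums of products of spheres}, Forum Math. Sigma \textbf{12} (2024).

\bibitem[Sul77]{Sul} D.~Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{47} (1977).

\bibitem[Wei99]{Wei99} M.~Weiss, \emph{Embeddings from the point of view of immersion theory. I}, Geom. Topol. \textbf{3} (1999).

\bibitem[Wei21]{Wei21} M.~Weiss, \emph{Rational Pontryagin classes of Euclidean fiber bundles}, Geom. Topol. \textbf{25} (2021).

\end{thebibliography}

\end{document}
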